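\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theo}{\indent\sc Theorem}[section]
\newtheorem{lemm}[theo]{\indent\sc Lemma}
\newtheorem{cor}[theo]{\indent\sc Corollary}
\newtheorem{prop}[theo]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{\indent\sc Definition}
\newtheorem{rem}[theo]{\indent\sc Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\h}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\limo}{\lim_{n\rightarrow\omega}}

\begin{document}

\title[Maximal amenability forces asymptotic freeness]{Maximal amenability forces asymptotic freeness in free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Popa's method deduces the maximal amenability of a MASA from the approximative orthogonality property. We prove the converse in free group factors, for words of every length: a MASA $A\subset M=L(\F_r)$ is maximal amenable if and only if $M$ and $A'\cap M^\omega$ are free with amalgamation over $A$. There is a version for all maximal amenable subalgebras. It follows from a ping-pong theorem for approximate commutants which holds in the von Neumann algebra of any hyperbolic group.
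\end{abstract}

\section*{Introduction}

In \cite{Popa}, Popa proved that the generator MASA of a free group factor $M$ is maximal amenable. His key step is the approximative orthogonality property (AOP), the vanishing of the traces of certain words of length four in the ultrapower $M^\omega$. This property was later checked for the radial MASA by Cameron, Fang, Ravichandran and White \cite{CFRW}, and for the cup subalgebra of a subfactor planar algebra by Brothier \cite{Brothier}. Stronger forms, involving the approximate commutant of an arbitrary diffuse subalgebra, were obtained by Houdayer \cite{Houdayer}, Wen \cite{Wen} and Brothier and Wen \cite{BW}. Each of these proofs uses an explicit description of the subalgebra.

Longer words are understood when a free product or a subgroup is given. Houdayer and Ioana \cite{HI} showed that diffuse subalgebras of two free components have free approximate commutants; see also Jekel and Kunnawalkam Elayavalli \cite{JKE}. Ariza Mej\'ia, Chifan, Fern\'andez Quero and Ioana \cite{ACFI} showed that $L(G)$ and $L(H)^\omega$ are free over $L(H)$ when $H$ is hyperbolically embedded in $G$.

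A general maximal amenable subalgebra of $M$ comes with no such description. What is known about it rests on the Peterson--Thom conjecture \cite{PT}, proved through the work of Hayes \cite{Hayes}, Belinschi and Capitaine \cite{BeCa} and Bordenave and Collins \cite{BoCo}. It absorbs the amenable subalgebras that it meets diffusely, and it is coarse, hence mixing \cite{HJKE}.

We show that the freeness seen in the examples is also a consequence of maximal amenability alone. Call two subalgebras $P_1,P_2\subset M$ \textit{disjoint} if no nonzero corner of $P_1$ is conjugate to a corner of $P_2$ by a partial isometry of $M$.

\begin{theo}\label{main}
Let $M=L(\F_r)$ with $2\leqslant r<\infty$, and let $P_1,\dots,P_k\subset M$ be maximal amenable. For each $i$, let $x_i\in M^\omega\ominus M$ commute with a diffuse von Neumann subalgebra of $P_i$. Let $b_1,\dots,b_{k-1}\in M$. Assume that for each $i<k$, either $P_i=P_{i+1}$ and $b_i\in M\ominus P_i$, or $P_i$ and $P_{i+1}$ are disjoint. Then
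$$E_M(x_1b_1x_2\cdots b_{k-1}x_k)=0.$$
\end{theo}

In particular, Popa's sufficient condition is necessary.

\begin{cor}\label{masa}
For a MASA $A\subset M=L(\F_r)$ the following are equivalent.
\begin{enumerate}
\item $A$ is maximal amenable.
\item $A$ is singular and has the AOP.
\item $M$ and $A'\cap M^\omega$ are free with amalgamation over $A$.
\end{enumerate}
\end{cor}

The factors that contain the cup subalgebras are interpolated free group factors \cite{GJS,Hartglass}. According to the recent preprint \cite{OpenAI}, these are all isomorphic to $L(\F_2)$. With that result, which is not used elsewhere, the corollary applies to the cup subalgebra as well as to the radial MASA.

We deduce Theorem \ref{main} from Theorem \ref{hyp}, which holds for every hyperbolic group $\Gamma$ and uses no random matrices. The crossed product of the Gromov boundary acts on $L^2(M^\omega)\ominus L^2(M)$. We show that a vector which commutes with a diffuse subalgebra of $M$ lies in a sum of subrepresentations of \textit{finite} dimension over $M$. These play the role of the fixed points of a group element. Their commutants are amenable subalgebras of amplifications of $M$, and they control all cancellation in a word.

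Several ideas come from earlier work. The Cotlar identity and its use for $L^p$ bounds are adapted from the free Hilbert transforms of Mei and Ricard \cite{MR}, which were first applied to ultrapowers in \cite{HI}. The use of the boundary goes back to Ozawa \cite{Ozawa}, and for maximal amenability to Boutonnet and Carderi \cite{BC}. The finiteness statement was suggested by the duplicity phenomenon for boundary realizations studied by Hebisch, Kuhn and Steger \cite{HKS}.

Two questions are not settled here. We do not prove the Peterson--Thom conjecture for hyperbolic groups \cite[Conjecture 5.7]{ACFI}, and this is why Theorem \ref{main} is stated for free groups. Also, the theorem says nothing about elements of $P^\omega$ that commute with no diffuse subalgebra of $P$.

\section{Approximative orthogonality, links and maximal amenability}

Let $(M,\tau)$ be a tracial von Neumann algebra and $\omega$ a free ultrafilter on $\mathbb N$. For $N\subset M$ we write $E_N$ for the trace preserving conditional expectation and $M\ominus N$ for its kernel. Inner products are linear on the left.

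\begin{defi}
A MASA $A\subset M$ has the AOP if $\tau(xbx^*b^*)=0$ whenever $x\in(A'\cap M^\omega)\ominus A^\omega$ and $b\in M\ominus A$.
\end{defi}

We use the following two results.

\begin{theo}[\cite{Popa}; see {\cite[Corollary 2.3]{CFRW}}]\label{popa}
In a separable II$_1$ factor, a singular MASA with the AOP is maximal amenable.
\end{theo}

\begin{theo}[\cite{Hayes,BeCa,BoCo}; see \cite{HJKE} for the interpolated case]\label{PT}
In an interpolated free group factor, in particular in $M_n(L(\F_r))$, two amenable von Neumann subalgebras with diffuse intersection generate an amenable von Neumann algebra.
\end{theo}

The next notion describes the elements across which cancellation can occur.

\begin{defi}\label{link}
Let $A_1,A_2\subset M$ be von Neumann subalgebras and put $M^\infty=M\overline\otimes\mathbb B(\ell^2)$. A \textit{link} from $A_1$ to $A_2$ is an element $v_1cv_2^*\in M$, where
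\begin{itemize}
\item $c$ belongs to an amenable von Neumann subalgebra $Q\subset qM^\infty q$, for some projection $q$ of finite trace;
\item $v_i$ is a bounded row with entries in $M$, and there is a normal $*$-homomorphism $\theta_i:A_i\to Q$, possibly not unital, with $av_i=v_i\theta_i(a)$ for all $a\in A_i$.
\end{itemize}
\end{defi}

For example, every element of an amenable subalgebra of $M$ containing $A_1$ and $A_2$ is a link.

\begin{prop}\label{freelinks}
Let $P_1,P_2\subset M=L(\F_r)$ be maximal amenable, let $A_i\subset P_i$ be diffuse and abelian, and let $m$ be a link from $A_1$ to $A_2$. If $P_1$ and $P_2$ are disjoint, then $m=0$. If $P_1=P_2$, then $m\in P_1$.
\end{prop}

\begin{proof}
Let $\cP$ be a maximal amenable subalgebra of $N=M_n(M)$. It is diffuse. If $e\in\cP$ is a projection and $R\subset eNe$ is amenable, then
\begin{equation}\label{absorb}
R\cap e\cP e\ \text{diffuse}\quad\Longrightarrow\quad R\subset\cP,
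\end{equation}
by Theorem \ref{PT} applied to $\cP$ and $R\oplus(1-e)\cP(1-e)$. In particular, $\cP$ contains every self-adjoint element of $eNe$ that commutes with a diffuse abelian subalgebra of $e\cP e$.

Write $m=v_1cv_2^*$ as in Definition \ref{link}. Since $M$ is a factor, we may assume that $q\in M_n(M)$. Choose a maximal amenable $\cP\subset M_n(M)$ containing $Q$. The element $v_iv_i^*$ commutes with $A_i$, so it lies in $P_i$. The element $v_i^*v_i$ is supported under $\theta_i(1)$ and commutes with $\theta_i(A_i)$, so it lies in $\cP$.

Let $v_i=w_i|v_i|$ be the polar decomposition. Then $aw_i=w_i\theta_i(a)$ for $a\in A_i$. The amenable algebra $w_i\cP w_i^*$ contains $A_iw_iw_i^*$, and the amenable algebra $w_i^*P_iw_i$ contains $\theta_i(A_i)w_i^*w_i$. By \eqref{absorb} they are contained in $P_i$ and in $\cP$ respectively. Hence $v_i\cP v_i^*\subset P_i$ and $v_i^*P_iv_i\subset\cP$, and therefore
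$$mP_2m^*\subset P_1,\qquad m^*P_1m\subset P_2.$$
Write $m=u|m|$. Then $|m|\in P_2$, and $u$ is the strong limit of $m(|m|+\varepsilon)^{-1}$. It follows that $uP_2u^*\subset P_1$ and $u^*P_1u\subset P_2$. So $u$ conjugates a corner of $P_2$ onto a corner of $P_1$, which proves the first assertion.

Suppose that $P_1=P_2=P$ and $u\neq0$. Choose a diffuse abelian subalgebra $D\subset u^*uPu^*u$. The matrix $\left(\begin{smallmatrix}0&u\\u^*&0\end{smallmatrix}\right)$ commutes with $\mathrm{diag}(udu^*,d)\in M_2(P)$ for all $d\in D$. Since $M_2(P)$ is maximal amenable in $M_2(M)$, it contains this matrix. Thus $u\in P$ and $m\in P$.
\end{proof}

\section{The boundary of a hyperbolic group and the ultrapower}

In this section $\Gamma$ is an infinite hyperbolic group and $M=L(\Gamma)$, with canonical unitaries $u_g$. We prove the following.

\begin{theo}\label{hyp}
Let $A_1,\dots,A_k\subset M$ be diffuse von Neumann subalgebras, and let $x_i\in A_i'\cap M^\omega$ satisfy $E_M(x_i)=0$. For $i<k$, let $b_i\in M$ be orthogonal to all links from $A_i$ to $A_{i+1}$. Then $E_M(x_1b_1x_2\cdots b_{k-1}x_k)=0$.
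\end{theo}

\subsection{Construction of the boundary algebra}
Fix a word length on $\Gamma$, and let $(g|h)=\frac12(|g|+|h|-|g^{-1}h|)$ be the Gromov product. Let $\cA$ be the set of functions $f:\Gamma\to\C$ for which there are $C,\varepsilon>0$ with
$$|f(g)-f(h)|\leqslant Ce^{-\varepsilon(g|h)}\quad\text{for all } g,h\in\Gamma.$$
It is a unital $*$-algebra, invariant under left translations. The compactification $\overline\Gamma=\Gamma\cup\partial\Gamma$ has a visual metric $d$ with $d(g,h)\leqslant e^{-\varepsilon(g|h)}$ for some $\varepsilon>0$, given by the chain construction of \cite[Chapter 7]{GH}. Hence $\cA$ is a dense subalgebra of $C(\overline\Gamma)$.

For $f\in\cA$, define an operator on $L^2(M)$ by
$$H_f\Big(\sum_gx_gu_g\Big)=\sum_gf(g)x_gu_g.$$
Let $B_0$ be the $*$-algebra spanned by the operators $u_gH_f$, where $u_g$ acts on the left, and let $B$ be its norm closure. The action of $\Gamma$ on $\overline\Gamma$ is amenable, so the full crossed product $C(\overline\Gamma)\rtimes\Gamma$ is nuclear \cite[Theorems 5.3.15 and 4.3.4]{BO}. Since $B$ is a quotient of it, \textit{the commutant of every representation of $B$ is amenable}.

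For $T\in B$, put $T^\sharp x=(T(x^*))^*$. Thus $u_g^\sharp x=xu_g^*$. If $k$ is real, then $H_k^\sharp$ multiplies the coefficient $x_g$ by $k(g^{-1})$.

Fix real functions $f,k\in\cA$. For $x,y\in L^2(M)$ and $g\in\Gamma$, put
\begin{equation}\label{eg}
e_g(x,y)=\big\langle(H_f-f(g))x,\ u_g(H_k-k(g^{-1}))y\big\rangle.
\end{equation}

\begin{lemm}\label{error}
There are $C,\delta>0$, depending only on $f$ and $k$, such that
\begin{equation}\label{tail}
\Big(\sum_{|g|=n}|e_g(x,y)|^2\Big)^{1/2}\leqslant Ce^{-\delta n}\|x\|_2\|y\|_2\quad\text{for all } n\geqslant0.
\end{equation}
Moreover $R(x,y)=\sum_ge_g(x,y)u_g$ belongs to $M$, and $\|R(x,y)\|\leqslant C\|x\|_2\|y\|_2$.
\end{lemm}

\begin{proof}
We have
$$e_g(x,y)=\sum_h\big(f(gh)-f(g)\big)\big(k(h)-k(g^{-1})\big)x_{gh}\overline{y_h}.$$
Since $(gh|g)+(h|g^{-1})=|g|$, there are $C',\varepsilon>0$ such that
$$|e_g(x,y)|\leqslant C'e^{-\varepsilon|g|}\langle\tilde x,u_g\tilde y\rangle,\quad\text{where }\tilde x=\sum_h|x_h|u_h,\ \tilde y=\sum_h|y_h|u_h.$$
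Hyperbolic groups have rapid decay \cite{Jolissaint,Harpe}: there is a polynomial $\pi$ such that $\|a\|\leqslant\pi(n)\|a\|_2$ whenever $a$ is supported on the sphere of radius $n$. By duality, the function $g\mapsto\langle\tilde x,u_g\tilde y\rangle$ has $\ell^2$ norm at most $\pi(n)\|x\|_2\|y\|_2$ on that sphere. This gives \eqref{tail}. Applying rapid decay again on each sphere and summing over $n$ gives the last assertion.
\end{proof}

The number $\langle x,u_gy\rangle$ is the coefficient of $xy^*$ at $g$. So when $x,y,H_fx,H_ky$ lie in $L^4(M)$, expanding \eqref{eg} gives a Cotlar identity:
\begin{equation}\label{cotlar}
(H_fx)(H_ky)^*-H_f\big(x(H_ky)^*\big)-H_k^\sharp\big((H_fx)y^*\big)+H_fH_k^\sharp(xy^*)=R(x,y).
\end{equation}

\begin{lemm}\label{Lp}
Every element of $B_0$ is bounded on $L^p(M)$ for $p=2,4,8,\dots$
\end{lemm}

\begin{proof}
It suffices to treat $H_f$ with $f$ real. It is bounded on $L^2(M)$. Suppose that it has finite norm $c$ on $L^p(M)$; then so does $H_f^\sharp$. Take $k=f$ and $x=y\in\C\Gamma$ in \eqref{cotlar}. H\"older's inequality gives
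$$\|H_fx\|_{2p}^2\leqslant2c\|x\|_{2p}\|H_fx\|_{2p}+(c^2+C)\|x\|_{2p}^2.$$
Hence $H_f$ is bounded on $L^{2p}(M)$.
\end{proof}

\subsection{The action on the ultrapower}
Put $\h=L^2(M^\omega)$, viewed inside the Hilbert space ultrapower of $L^2(M)$. The subspace $\h_0=\h\ominus L^2(M)$ consists of the elements represented by sequences that tend weakly to $0$ along $\omega$.

Let $\cL$ be the set of classes of sequences that are bounded in $L^p(M)$ for every finite $p$. By spectral truncation, $M^\omega\subset\cL\subset\h$. By H\"older's inequality, $\cL$ is a $*$-algebra under termwise operations. Put $\cL_0=\cL\cap\h_0$.

By Lemma \ref{Lp}, the termwise actions of $B_0$ and $B_0^\sharp$ preserve $\cL$. So $B$ and $B^\sharp$ act on $\h$, and they preserve $\h_0$. We denote by $\cC$ the commutant of $B$ on $\h_0$. The left action of $M$ is normal and generated by the $u_g$, so $\cC$ commutes with it.

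For fixed $g$ we have $f(hg)-f(h)\to0$ as $h\to\infty$. So the commutator of $H_f$ with right multiplication by $u_g$ is compact on $L^2(M)$, and it vanishes on $\h_0$. By normality, \textit{$\cC$ contains the right multiplications by elements of $M$}.

\begin{prop}\label{nocancel}
Let $x,y\in M^\omega\ominus M$, and assume that $x^*\perp\cC y$. Then $xy\in\cC x$. In particular, $E_M(xy)=0$.
\end{prop}

\begin{proof}
For $m\in M$ we have $\langle xy,m\rangle=\langle ym^*,x^*\rangle=0$. Thus $xy\in\h_0$.

Fix a real $f\in\cA$. For $s\in\cL_0$ and $v\in\cL$, put
$$D(s,v)=H_f(sv)-(H_fs)v.$$
We claim that
\begin{equation}\label{balanced}
D(s,Tv)=D\big((T^*)^\sharp s,v\big)\quad\text{for all } T\in B_0.
\end{equation}
The operators $T$ for which this holds for all $s$ and $v$ form an algebra. It contains $u_g$, because $H_f(su_g)=(H_fs)u_g$. It remains to treat $T=H_k$ with $k$ real.

Let $u\in\cL$, and apply \eqref{cotlar} termwise to representatives of $u$ and $v$. By \eqref{tail}, the sequence $R(u_n,v_n)$ is relatively compact in $L^2(M)$, so its class is orthogonal to $s$. Pairing with $s$ and using $\langle ab^*,s\rangle=\langle a,sb\rangle$, we get
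$$\Big\langle u,\ H_f\big(s(H_kv)\big)-(H_fs)(H_kv)-H_f\big((H_k^\sharp s)v\big)+(H_fH_k^\sharp s)v\Big\rangle=0.$$
Since $u$ is arbitrary, this proves \eqref{balanced}.

For fixed $u\in M^\omega$ we have
$$\langle D(s,v),u\rangle=\big\langle v,\ s^*(H_fu)-(H_fs)^*u\big\rangle=\big\langle s,\ (H_fu)v^*-H_f(uv^*)\big\rangle.$$
So this expression is separately continuous in $s$ and $v$ for the norm of $\h$.

The projection onto $\overline{\cC y}$ belongs to the bicommutant of $B_0$ on $\h_0$. It fixes $y$ and kills $x^*$. By the Kaplansky density theorem, there are self-adjoint $T_j\in B_0$ with $T_jy\to y$ and $T_jx^*\to0$. Then $T_j^\sharp x\to0$, and \eqref{balanced} gives $D(x,y)=0$.

It follows that $S(xy)=(Sx)y$ for all $S\in B_0$. Therefore $Sx\mapsto S(xy)$ extends to an operator $\overline{Bx}\to\h_0$ of norm at most $\|y\|$ which commutes with $B$. Extended by zero on the orthogonal complement, it is an element of $\cC$ that sends $x$ to $xy$.
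\end{proof}

\subsection{Central vectors and finite dimensional submodules}
A \textit{submodule} will be a closed $B$-invariant subspace of $\h_0$. It is in particular a left $M$-module. For $\xi,\eta\in\h$, put
$$[\xi,\eta]=E_M(\xi\eta^*)\in L^1(M),\quad\text{so that}\quad\langle\xi,m\eta\rangle=\tau([\xi,\eta]m^*)\ \text{ for } m\in M.$$
A vector $\xi$ is \textit{bounded} if $m\mapsto m\xi$ extends to a bounded operator on $L^2(M)$. In that case $[\xi,\xi]\in M$, and $[\eta,\xi]\in L^2(M)$ for every $\eta$.

Any left $M$-module $K\subset\h$ is isomorphic to a sum $\bigoplus_iL^2(M)q_i$, with projections $q_i\in M$. The vectors $\eta_i\in K$ that correspond to the $q_i$ are bounded, and they satisfy
\begin{equation}\label{basis}
\dim_MK=\sum_i\|\eta_i\|^2,\qquad\sum_i\|[\eta_i,\zeta]\|_2^2\leqslant\|\zeta\|^2\quad\text{for all }\zeta\in\h.
\end{equation}

\begin{lemm}\label{criterion}
Let $\xi\in\h_0$, let $w\in\h$ be nonzero, and let $(\zeta_n)$ be a norm bounded sequence in $\h$. Assume that
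\begin{equation}\label{pairing}
\langle H_kw,m\rangle=\limo\langle H_k\xi,m_n\zeta_n\rangle
\end{equation}
for all real $k\in\cA$ and all $m=(m_n)\in M^\omega$. Then $\overline{B\xi}$ contains a nonzero submodule of finite dimension over $M$.
\end{lemm}

\begin{proof}
Let $\mathcal G$ be the closure of $\{(S\xi,Sw):S\in B_0\}$ in $\h\oplus\h$. Replacing $m$ by $u_g^*m$ in \eqref{pairing}, and using linearity and continuity, we get
$$\langle v,m\rangle=\limo\langle\eta,m_n\zeta_n\rangle\quad\text{for all }(\eta,v)\in\mathcal G,\ m\in M^\omega.$$
In particular, $\eta=0$ forces $v=0$. So $\mathcal G$ is the graph of a closed operator $\Lambda$, densely defined in $\overline{B\xi}$. It is nonzero because $\Lambda\xi=w$.

Since $\mathcal G$ is invariant under $B$, the spectral subspaces of $|\Lambda|$ are submodules. Choose $t>0$ such that the spectral subspace $K$ for $[t,1/t]$ is nonzero, and take $\eta_i\in K$ as in \eqref{basis}. The displayed formula gives $\|\Lambda\eta_i\|\leqslant\limo\|[\eta_i,\zeta_n]\|_2$. Summing over finite sets of indices, we obtain
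$$t^2\dim_MK\leqslant\sum_i\|\Lambda\eta_i\|^2\leqslant\sup_n\|\zeta_n\|^2.\qedhere$$
\end{proof}

\begin{lemm}\label{finite}
Let $A\subset M$ be diffuse, and let $\xi\in\h_0$ be a nonzero bounded vector with $a\xi=\xi a$ for all $a\in A$. Then $\overline{B\xi}$ contains a nonzero submodule of finite dimension over $M$.
\end{lemm}

\begin{proof}
Choose unitaries $y_n\in A$ tending weakly to $0$, and put $y=(y_n)\in M^\omega\ominus M$. Fix a real $f\in\cA$. For $m\in M$ we have $H_f(ym)=(H_fy)m$, that is,
\begin{equation}\label{commute}
\limo\|H_f(y_nm)-(H_fy_n)m\|_2=0.
\end{equation}
The $L^1$ norm of this difference is at most $2\|f\|_\infty\|m\|_2$. Hence \eqref{commute} holds for all $m\in L^2(M)$ with the $L^1$ norm in place of the $L^2$ norm.

Consider the norm bounded sequence in $\h$ given by
$$\zeta_n=H_f(y_n\xi)-(H_fy_n)\xi.$$
The second term makes sense because $\xi$ is bounded. Since $\xi$ commutes with $A$, we have $H_f(y_n\xi)=(H_f\xi)y_n$, and $[\eta y_n,\xi]=[\eta,\xi]y_n$ for all $\eta$. So the sequence $[\zeta_n,\xi]$ represents the vector
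$$d_f=[H_f\xi,\xi]\,y-(H_fy)[\xi,\xi]\in\h.$$

Let $k\in\cA$ be real. Formula \eqref{eg} makes sense for vectors of $\h$, and \eqref{tail} still holds for them, by passing to the limit along representatives. Expanding it as before, we get the following identity in $L^1(M)$:
\begin{align*}
\sum_ge_g(y_n\xi,\xi)u_g={}&[H_f(y_n\xi),H_k\xi]-H_f\big(y_n[\xi,H_k\xi]\big)\\
&-H_k^\sharp\Big([H_f(y_n\xi),\xi]-H_f\big(y_n[\xi,\xi]\big)\Big).
\end{align*}
Here $H_f$ and $H_k^\sharp$ are only applied to elements of $L^2(M)$ or of $\h$. The vectors $y_n\xi$ tend weakly to $0$, so each coefficient $e_g(y_n\xi,\xi)$ tends to $0$. By \eqref{tail}, the left side tends to $0$ in $L^2(M)$.

On the right side, apply \eqref{commute} with $m=[\xi,\xi]$, and its $L^1$ version with $m=[\xi,H_k\xi]$. We find that $[\zeta_n,H_k\xi]-H_k^\sharp[\zeta_n,\xi]$ tends to $0$ in $L^1(M)$ along $\omega$. Taking adjoints,
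$$\limo\big\|[H_k\xi,\zeta_n]-H_k[\xi,\zeta_n]\big\|_1=0.$$
This gives \eqref{pairing} with $w=d_f^*$. If $d_f\neq0$ for some $f$, we conclude by Lemma \ref{criterion}.

Suppose now that $d_f=0$ for every real $f\in\cA$. Put $w=y[\xi,\xi]$, which is nonzero. For every real $k\in\cA$ we have
$$H_kw=(H_ky)[\xi,\xi]=[H_k\xi,\xi]\,y.$$
The last vector is represented by the sequence $[H_k\xi,y_n^*\xi]$. So \eqref{pairing} holds with $y_n^*\xi$ in place of $\zeta_n$, and Lemma \ref{criterion} applies again.
\end{proof}

\begin{prop}\label{ends}
Let $A\subset M$ be diffuse, and let $x\in A'\cap M^\omega$ satisfy $E_M(x)=0$. There are projections $p_j\in\cC$, commuting with the right action of $A$, such that $\dim_M(p_j\h_0)<\infty$ and $\|p_jx-x\|_2\to0$.
\end{prop}

\begin{proof}
Let $\mathrm{Tr}$ be the canonical semifinite trace on the commutant of the left action of $M$ on $\h_0$, so that $\mathrm{Tr}(p)=\dim_M(p\h_0)$ for projections. Let $z$ be the supremum of the projections of $\cC$ with finite trace. It is central in $\cC$, and $\mathrm{Tr}$ is semifinite on $z\cC$.

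The projection $z$ commutes with both actions of $M$. Hence $\xi=(1-z)x$ is bounded and commutes with $A$. The space $\overline{B\xi}\subset(1-z)\h_0$ contains no nonzero submodule of finite dimension, so $\xi=0$ by Lemma \ref{finite}.

The normal positive functional $c\mapsto\langle cx,x\rangle$ on $z\cC$ has a density $h\in L^1(z\cC,\mathrm{Tr})$. For a unitary $a\in A$ we have
$$\langle c(xa),xa\rangle=\langle c(ax),ax\rangle=\langle cx,x\rangle.$$
Thus $h$ commutes with the right action of $A$. Let $p_j$ be the spectral projection of $h$ for $(1/j,\infty)$. It has finite trace. The $p_j$ increase to the support of $h$, which fixes $x$.
\end{proof}

\begin{cor}\label{separate}
For $i=1,2$, let $A_i\subset M$ be diffuse and let $x_i\in A_i'\cap M^\omega$ satisfy $E_M(x_i)=0$. If $b\in M$ is orthogonal to all links from $A_1$ to $A_2$, then $x_1\perp\cC(bx_2)$.
\end{cor}

\begin{proof}
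Let $c\in\cC$. By Proposition \ref{ends}, it suffices to prove that $\langle cp_1x_1,bp_2x_2\rangle=0$ whenever $p_i\in\cC$ is a projection of finite trace that commutes with the right action of $A_i$. We show that $[cp_1x_1,p_2x_2]$ is a link.

The external direct sum $K=p_1\h_0\oplus p_2\h_0$ has finite dimension over $M$. Identify it with the module of rows $(L^2(M)\otimes\ell^2)q$, where $q\in M^\infty$ has finite trace. Bounded vectors are then bounded rows, and $[v,v']=vv'^*$. The commutant of $B$ on $K$ consists of the right multiplications by a von Neumann subalgebra $Q\subset qM^\infty q$, and $Q$ is amenable.

The right action of $A_i$ on the $i$th summand gives a normal $*$-homomorphism $\theta_i:A_i\to Q$. The vector $p_ix_i$ gives a bounded row $v_i$ with $av_i=v_i\theta_i(a)$. The operator $p_2cp_1$, from the first summand to the second, gives an element $c_0\in Q$. Hence $[cp_1x_1,p_2x_2]=v_1c_0v_2^*$ is a link.
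\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{hyp}]
Corollary \ref{separate}, applied to $x_i^*$ and $x_{i+1}$, gives
\begin{equation}\label{junction}
x_i^*\perp\cC(b_ix_{i+1})\quad\text{for all } i<k.
\end{equation}
Put $w_i=x_ib_ix_{i+1}\cdots b_{k-1}x_k$. We show by decreasing induction that $w_i\in\cC x_i$. This is clear for $i=k$.

Suppose that $w_{i+1}=cx_{i+1}$ with $c\in\cC$. Then $y=b_iw_{i+1}=c(b_ix_{i+1})$ belongs to $M^\omega\ominus M$, and $x_i^*\perp\cC y$ by \eqref{junction}. By Proposition \ref{nocancel}, $w_i=x_iy\in\cC x_i$. In particular $w_1\in\h_0$, which is the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a diffuse abelian subalgebra $A_i\subset P_i$ that commutes with $x_i$. By Proposition \ref{freelinks}, $b_i$ is orthogonal to all links from $A_i$ to $A_{i+1}$. Apply Theorem \ref{hyp} to $\Gamma=\F_r$.
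\end{proof}

\begin{proof}[Proof of Corollary \ref{masa}]
Assume (1). For $x\in A'\cap M^\omega$ we have $E_M(x)\in A'\cap M=A$, so $E_M(x)=E_A(x)$. Consider an alternating word in elements of $M\ominus A$ and $(A'\cap M^\omega)\ominus A$, with at least one letter of the second kind. By Theorem \ref{main} and the $M$-bimodularity of $E_M$, its expectation onto $M$ is zero. This proves (3).

Assume (3). The AOP follows at once. Let $u\in M$ be a unitary that normalizes $A$, and put $b=u-E_A(u)$. Then $ba=(uau^*)b$ for all $a\in A$. Take a unitary $y\in A^\omega\ominus A$, and put $y'=uyu^*\in A^\omega\ominus A$. We have $by=y'b$, so freeness gives
$$\|b\|_2^2=\tau(b^*y'^*by)=0.$$
Thus $A$ is singular, and (2) holds. Finally, (2) implies (1) by Theorem \ref{popa}.
\end{proof}

\begin{rem}
Let $P\subset L(\F_r)$ be maximal amenable with diffuse center $Z$. Then $Z'\cap L(\F_r)=P$ by \eqref{absorb}, and the same proof shows that $L(\F_r)$ and $Z'\cap L(\F_r)^\omega$ are free over $P$. The latter algebra contains $P^\omega$. So $P$ is an asymptotically free factor in the sense of \cite{ACFI}.
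\end{rem}

Free groups entered only through Theorem \ref{PT}. For subalgebras that come from subgroups it is not needed, and we get a result for all hyperbolic groups, including those with property (T).

\begin{cor}
Let $H$ be an infinite maximal amenable subgroup of a hyperbolic group $\Gamma$. Then Theorem \ref{main} holds for $M=L(\Gamma)$ and $P_1=\dots=P_k=L(H)$.
\end{cor}

\begin{proof}
The group $H$ is the stabilizer of a two point set $\Omega\subset\partial\Gamma$. It acts properly on $\partial\Gamma\setminus\Omega$, and $g\Omega\cap\Omega=\emptyset$ for $g\notin H$. On $\h_0$, the algebra $C(\overline\Gamma)$ acts through $C(\partial\Gamma)$. Let $e$ be the spectral projection of $\Omega$. It commutes with $\cC$, and by normality $ebe=0$ for all $b\in M\ominus L(H)$.

Let $x\in\h_0$ commute with a diffuse subalgebra $A\subset L(H)$. We show that $ex=x$ by an averaging argument in the style of \cite{BC}. Let $0\leqslant f\leqslant1$ be continuous with compact support in $\partial\Gamma\setminus\Omega$. On $\h_0$ we have $H_fu_hH_f=0$ for all but finitely many $h\in H$. So for each $N$ we can choose unitaries $a_1,\dots,a_N\in A$ with $\|H_fa_i^*a_jH_f\|\leqslant1/N$ for $i\neq j$. The matrix $(H_fa_i^*a_jH_f)_{i,j}$ then has norm at most $2$, and so does $\sum_ia_iH_f^2a_i^*$. Hence
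$$N\|H_fx\|^2=\sum_i\|H_f(xa_i^*)\|^2=\sum_i\|H_f(a_i^*x)\|^2\leqslant2\|x\|^2.$$
Thus $H_fx=0$ for all such $f$, and $ex=x$.

Applying this to $x_i^*$ and $x_{i+1}$ gives \eqref{junction}. We conclude as in the proof of Theorem \ref{hyp}.
\end{proof}

\end{document}
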